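\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsthm,amssymb,amsfonts,amsmath,hyperref}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem*{intromain}{Theorem \ref{thm:main}}
\newtheorem*{introappl}{Theorem \ref{thm:appl}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ch}{\operatorname{ch}}
\numberwithin{equation}{section}

\begin{document}
\title{On Higgs bundles with smooth spectral varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold. We show that every smooth spectral variety in $T^*X$ comes, after a general rotation, from a representation of $\pi_1(X)$ over a non-archimedean field of characteristic $2$. Thus the fundamental group governs the spectral variety of a Higgs bundle with arbitrary Chern classes, as long as that variety is smooth. If $\pi_1(X)$ is finite, the zero section is the only compact complex submanifold of $T^*X$ of dimension $\dim X$. If a fibration identifies $\pi_1(X)$ with the orbifold fundamental group of a curve, every such submanifold comes from a spectral curve. For projective $X$ these consequences allow singularities in codimension three, and this bound is sharp.
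\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection*{Motivation and statement of results}
Let $f:X\to C$ be a relatively minimal non-isotrivial elliptic surface over a curve of genus at least $2$. Varma \cite{varma} proved that semistable Higgs bundles on $X$ with vertical determinant and $c_2=0$ come from parabolic Higgs bundles on $C$. His theorem was suggested by the isomorphism
\[
\pi_1(X)\cong\pi_1^{orb}(C), \tag{$*$}
\]
together with Simpson's correspondence \cite{simpson} between local systems and semistable Higgs bundles with vanishing Chern classes.

For other Chern classes there is no local system, and one may ask whether the fundamental group still has any influence. The basic invariant of a Higgs bundle $(E,\theta)$ is its \emph{spectral variety}, the compact subvariety of $T^*X$ formed by the eigenvalues of $\theta$. On ruled surfaces and on certain elliptic surfaces, Chen and Ng\^o \cite{cn} showed that all spectral varieties come from the base curve, because all symmetric differentials do. This reasoning is not available in general: a simply connected variety can have ample cotangent bundle.

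We show that in every dimension and rank the fundamental group does control spectral varieties, provided they are not too singular.

An \emph{immersed spectral variety} is a holomorphic immersion $\iota:Y\to T^*X$, where $Y$ is a compact connected complex manifold of dimension $\dim X$. The projection $\pi:Y\to X$ is finite, say of degree $r$. Away from the branch locus the sheets of $Y$ are graphs of closed holomorphic forms $dS_1,\ldots,dS_r$. Besides smooth spectral curves, typical examples are the relative zero loci of holomorphic $1$-forms on smooth proper families over $X$, when these loci are cut out transversally.

Let $\Lambda$ be the Novikov field
\[
\Lambda=\Big\{\sum_k b_kq^{a_k}\ :\ b_k\in\mathbb{F}_2,\ a_k\in\R,\ a_k\to+\infty\Big\},\qquad |q^a|=e^{-a}.
\]
A \emph{harmonic norm with spectral variety $Y$} on a local system of $\Lambda$-vector spaces on $X$ is a family of norms on its stalks which, away from the branch locus and in suitable local flat frames, has the form
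\[
\Big\|\sum_i c_ie_i\Big\|=\max_i|c_i|\,e^{-\re S_i}.
\]
Geometrically, it is an equivariant map from the universal cover of $X$ to the completed Bruhat--Tits building of $GL_r(\Lambda)$ whose differential is described by $Y$. Our main result is the following.

\begin{intromain}
Let $X$ be a compact connected K\"ahler manifold and $\iota:Y\to T^*X$ an immersed spectral variety of degree $r$. For all but countably many $c\in\C$ with $|c|=1$, there is a local system of $\Lambda$-vector spaces of rank $r$ on $X$ which carries a harmonic norm with spectral variety $c\,\iota:Y\to T^*X$.
\end{intromain}

The point is that the local system is defined on all of $X$, including the branch locus. Call an irreducible component $Z$ of a spectral variety \emph{mild} if its normalization is smooth and immersed in $T^*X$ outside a closed analytic subset of codimension at least $3$.

\begin{introappl}
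Let $(E,\theta)$ be any Higgs bundle on a smooth complex projective variety $X$. Let $Z$ be a mild component of its spectral variety, with normalization $Y$.
\begin{enumerate}
\item[(a)] If every linear representation of $\pi_1(X)$ in characteristic $2$ has finite image, then $Z$ is the zero section.
\item[(b)] If $\pi_1(X)$ contains no free group of rank $2$, then $Y\to X$ is \'etale.
\item[(c)] Let $f:X\to C$ be a fibration onto a curve such that the fundamental group of a general fiber has finite image in $\pi_1(X)$. Then $Y$ is the normalization of $X\times_C\Sigma$ for a smooth curve $\Sigma$ finite over $C$, and the tautological $1$-form on $Y$ is pulled back from $\Sigma$.
\end{enumerate}
\end{introappl}

No stability and no condition on Chern classes is assumed. Part (c) applies to every fibration satisfying $(*)$, whatever its fibers. Part (a) is a holomorphic counterpart of Arnold's nearby Lagrangian conjecture, without an exactness assumption. It fails if singularities in codimension $2$ are allowed (subsection \ref{subs:example}). For immersed spectral varieties, all three parts hold on compact K\"ahler manifolds.

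\subsection*{Strategy}
The manifold $Y$ is Lagrangian for the holomorphic symplectic form $\sigma$ of $T^*X$. We use an almost complex structure $J$ which is compatible with $\re\sigma$ and anticommutes with the given complex structure. The integral of $\sigma$ over a nonconstant $J$-holomorphic curve is then a positive real number. As $Y$ has only countably many periods, a general rotation of $Y$ bounds no $J$-holomorphic discs.

The stalk of our local system at a general point $x$ has basis $\pi^{-1}(x)$. Transport along a path counts, modulo $2$, strips with one side on $Y$ and the other on the moving cotangent fiber. For a short path the diagonal terms dominate, and this gives the harmonic norm.

The logarithm of the norm of a flat section is plurisubharmonic. Theorem \ref{thm:appl} follows from the maximum principle, first for immersed spectral varieties and then in general by restriction to a surface.

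\subsection*{Related work and further comments}
The passage from representations to spectral varieties is well known. It is given by Simpson's theory over $\C$ and by the harmonic maps of Gromov and Schoen \cite{gs} over local fields; see also \cite{bkt}. Theorem \ref{thm:main} goes in the opposite direction. In rank $2$ that direction was studied by Bogomolov and de Oliveira \cite{bdo} and by He and Liu \cite{hl}, and our example follows \cite{bdo}. In arbitrary rank, the results of \cite{cn,hlm,pw} describe spectral varieties under assumptions on the cotangent bundle or the curvature of $X$. Our assumptions on $X$ concern only $\pi_1(X)$.

Several ideas of the proof are borrowed. The exclusion of discs for a general phase is due to Solomon and Verbitsky \cite{sv}, for hyperk\"ahler manifolds. Counting strips with a moving boundary is the family Floer theory of Fukaya and Abouzaid \cite{abouzaid}. On curves, Nho \cite{nho} used it to recover the non-abelianization of Gaiotto, Moore and Neitzke \cite{gmn}, and the link between spectral curves and buildings was proposed in \cite{knps}. Related constructions appear in \cite{ik,ks}. What we add is the harmonic norm in arbitrary dimension, and the resulting restrictions on spectral varieties.

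Characteristic $2$ is used to avoid signs. Proposition \ref{prop:complex} shows that a smooth spectral variety comes from a \emph{complex} local system exactly when $K_{Y/X}$ is numerically divisible by $2$. We have not been able to decide whether this always holds. We also do not characterize the spectral varieties with worse singularities that come from $\pi_1(X)$.

\section{Preliminaries}
Throughout, $X$ is a compact connected K\"ahler manifold of dimension $n$. We write $M=T^*X$, with tautological holomorphic $1$-form $\vartheta$ and $\sigma=d\vartheta$. A Higgs bundle on $X$ defines a coherent sheaf on $M$, and its spectral variety is the reduced support of that sheaf.

\subsection{Spectral varieties}
Let $\iota:Y\to M$ be an immersed spectral variety and put $\lambda=\iota^*\vartheta$. The fibers of $\pi:Y\to X$ are compact and immersed in vector spaces, so $\pi$ is finite and surjective. Let $X^\circ$ be the complement of its branch locus. Over a small ball in $X^\circ$, the sheets of $Y$ are graphs of holomorphic $1$-forms $\lambda_1,\ldots,\lambda_r$. These forms are uniformly bounded, as $Y$ is compact.

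\begin{lem}\label{lem:closed}
The form $\lambda$ is closed, so $\iota$ is Lagrangian for $\sigma$.
\end{lem}
\begin{proof}
We may assume $n\geq2$. If $\kappa$ is the K\"ahler form, then $d\lambda\wedge d\bar\lambda\wedge\pi^*\kappa^{n-2}$ is exact and nonnegative, hence zero. So $d\lambda=0$ over $X^\circ$, and therefore everywhere.
\end{proof}

Let $P\subset\C$ be the set of integrals $\int_\ell\lambda$ over paths $\ell:[0,1]\to Y$ with $\iota(\ell(0))=\iota(\ell(1))$. Put $Q=Y\times_MY\subset Y\times Y$.

\begin{lem}\label{lem:periods}
The set $P$ is countable. There are a neighbourhood $N$ of $Q$ and a smooth function $F:N\to\C$, vanishing on $Q$, such that
\[
\int_\ell\lambda-F(\ell(0),\ell(1))\in P\qquad\text{whenever }(\ell(0),\ell(1))\in N.
\]
\end{lem}
\begin{proof}
The set $Q$ is compact analytic. So it has finitely many connected components, its paths can be made piecewise smooth, and it is a deformation retract of a neighbourhood $N$. The closed form $p_2^*\lambda-p_1^*\lambda$ vanishes along paths in $Q$. Hence it has a primitive $F$ on $N$ which vanishes on $Q$.

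The displayed expression does not change when we extend $\ell$ by moving its pair of end points inside $N$. Moving this pair into $Q$ proves the second claim. Moving it to one of finitely many base points of $Q$ shows that $P$ is a finite union of cosets of the period group of $\lambda$.
\end{proof}

We call $Y$ \emph{generic} if $P$ contains no positive real number. Replacing $\iota$ by $c\iota$ multiplies $P$ by $c$. So $c\iota$ is generic for all but countably many $c$ of absolute value $1$.

\subsection{Harmonic norms}
\begin{defi}
Let $V$ be a local system of rank $r$ on $X$ over a field with a non-archimedean absolute value. A harmonic norm on $V$ with spectral variety $Y$ is a family of norms on the stalks over $X^\circ$ with the following property. Near each point of $X^\circ$ there are a flat frame $e_1,\ldots,e_r$ and primitives $S_i$ of $\lambda_i$ such that
\begin{equation}\label{e:norm}
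\Big\|\sum_ic_ie_i\Big\|_x=\max_i|c_i|\,e^{-\re S_i(x)}.
\end{equation}
\end{defi}

\begin{lem}\label{lem:psh}
For every nonzero flat section $s$ of $V$ on a ball $B\subset X$, the function $\log\|s\|$ extends to a continuous plurisubharmonic function on $B$. In particular the norms extend over $X$.
\end{lem}
\begin{proof}
On $B\cap X^\circ$ the function is locally a maximum of pluriharmonic functions with uniformly bounded gradients. The branch locus has real codimension at least $2$, so almost every segment in $B$ avoids it. Hence $\log\|s\|$ has a locally Lipschitz extension. A continuous function which is plurisubharmonic outside a proper analytic subset is plurisubharmonic.
\end{proof}

The next proposition is how we shall use Theorem \ref{thm:main}.

\begin{prop}\label{prop:max}
Assume $V$ carries a harmonic norm with spectral variety $Y$.
\begin{enumerate}
\item[(i)] Let $g:W\to X$ be a holomorphic map from a compact connected complex manifold. If $g^*V$ has finite monodromy, then $g^*\lambda_i=0$ on $g^{-1}(X^\circ)$ for every $i$.
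\item[(ii)] If the monodromy group of $V$ is virtually solvable, then $\pi$ is \'etale.
\end{enumerate}
\end{prop}
\begin{proof}
(i) On a connected finite \'etale cover of $W$, each local flat section of $g^*V$ extends globally. By Lemma \ref{lem:psh} and the maximum principle its norm is constant. For the section $e_i$ this says that $\re S_i\circ g$ is locally constant.

(ii) Extend the absolute value to an algebraic closure of the field. Formula \eqref{e:norm} still defines a harmonic norm after this extension. Indeed, two frames define the same norm exactly when the entries of the transition matrix and its inverse satisfy bounds given by the norms of the frame vectors.

By the Lie--Kolchin theorem, $V$ now contains a flat line on a connected finite \'etale cover $X'$. Let $s$ generate this line on the universal cover. Deck transformations over $X'$ change $\log\|s\|$ by constants. So $d^c\log\|s\|$ descends to $X'$, and $dd^c\log\|s\|$ is an exact positive current on $X'$. It vanishes because $X'$ is compact K\"ahler. Thus
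\[
\eta=-2\partial\log\|s\|
\]
is a holomorphic $1$-form on $X'$. By \eqref{e:norm} it equals some $\lambda_i$ on an open set. The component $Y'$ of $Y\times_XX'$ containing that sheet is therefore immersed in the graph of $\eta$. So $Y'\to X'$ is \'etale. As $Y'\to Y$ is \'etale and surjective, $\pi$ is \'etale.
\end{proof}

\subsection{Holomorphic curves in the cotangent bundle}\label{subs:curves}
Identify $M$ with the real cotangent bundle by taking real parts. Put $\alpha=\re\vartheta$ and $\omega=d\alpha=\re\sigma$. The Levi-Civita connection splits the tangent space at $(x,p)$ as $T_xX\oplus T_x^*X$. As the metric is K\"ahler, the complex structure $I$ of $M$ respects the splitting, and
\[
\begin{gathered}
I(v,\eta)=(Iv,\eta\circ I),\qquad \alpha(v,\eta)=p(v),\\
\omega\big((v,\eta),(v',\eta')\big)=\eta(v')-\eta'(v).
\end{gathered}
\]
Write $\rho=|p|$, and scale the metric so that $\rho<1/2$ on $\iota(Y)$. Choose a smooth positive function $m$ on $M$ with $m=\rho$ where $\rho\geq1$. Define
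\[
J(v,\eta)=(m^{-1}\eta^\sharp,\,-m\,v^\flat).
\]
Then $J^2=-1$, and $\omega(\cdot,J\cdot)$ is the $I$-invariant metric $m|v|^2+m^{-1}|\eta|^2$. We use this metric on $M$. A map $u(s,t)$ is $J$-holomorphic if $\partial_su+J\partial_tu=0$.

\begin{lem}\label{lem:J}
Let $u$ be $J$-holomorphic.
\begin{enumerate}
\item[(i)] We have $u^*\sigma=|\partial_su|^2\,ds\wedge dt$.
\item[(ii)] Where $\rho\circ u>1$, the function $\log\rho\circ u$ is subharmonic and
\[
\partial_t(\log\rho\circ u)=-\rho^{-1}\alpha(\partial_su).
\]
\end{enumerate}
\end{lem}
\begin{proof}
We have $\sigma(a,b)=\omega(a,b)-i\,\omega(Ia,b)$. Hence $\sigma(a,Ja)=|a|^2-i\langle Ia,a\rangle=|a|^2$, which is (i).

Where $\rho>1$ we have $d\rho\circ J=-\alpha$, and this gives the formula in (ii). It also shows, with $a=\partial_su=(v,\eta)$, that
\[
\Delta(\log\rho\circ u)=d(\alpha/\rho)(a,Ja)
=\Big(|v|^2-\frac{p(v)^2}{\rho^2}\Big)+\frac1{\rho^2}\Big(|\eta|^2-\frac{\langle p,\eta\rangle^2}{\rho^2}\Big)\geq0.\qedhere
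\]
\end{proof}

By a \emph{path} in $X$ we now mean a smooth map $\gamma:\R\to X$, constant near $\pm\infty$, with end points $x,x'\in X^\circ$. A \emph{perturbation} is a smooth family $\nu(s,t,\cdot)$ of vector fields on $M$, with compact support in $\R\times(0,1)\times\{\rho<1\}$.

\begin{defi}
Let $y\in\pi^{-1}(x)$ and $y'\in\pi^{-1}(x')$. A strip for $(\gamma,\nu)$ from $y$ to $y'$ is a pair of smooth maps $u:\R\times[0,1]\to M$ and $\ell:\R\to Y$ satisfying
\begin{equation}\label{e:strip}
\partial_su+J\partial_tu=\nu(s,t,u),\qquad u(s,0)=\iota(\ell(s)),\qquad u(s,1)\in T^*_{\gamma(s)}X.
\end{equation}
We require the energy $\mathcal E(u)=\frac12\int|du|^2$ to be finite, and $(u,\ell)$ to converge to $(\iota(y),y)$ as $s\to-\infty$ and to $(\iota(y'),y')$ as $s\to+\infty$. The action of the strip is
\[
A(u,\ell)=\re\int_\ell\lambda.
\]
The strip is stationary at $x$ if $\gamma\equiv x$ and $\nu=0$.
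\end{defi}

We use the following standard facts about \eqref{e:strip}; see \cite{floer,oh,rs,ms} and \cite[Sections 8, 9]{seidel}. They are usually stated for embedded Lagrangians. They apply here because the lift $\ell$ is part of the data and $|\ell'|\leq\mathrm{const}\cdot|\partial_su|$, so that short boundary arcs lie on embedded pieces of $Y$. Note that $Y$ is transverse to $T_x^*X$ for $x\in X^\circ$.
\begin{enumerate}
\item[(F1)] Consider local solutions with convergent data, bounded energies, and images in a compact set. If their gradients are bounded, a subsequence converges with all derivatives on compact sets. Otherwise rescaling produces a \emph{bubble}. This is a nonconstant $J$-holomorphic map of finite energy and bounded image, defined either on $\C$, or on a half-plane whose boundary maps to a cotangent fiber or is lifted to $Y$. If the energies tend to $0$, the gradients tend to $0$ on compact sets.
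\item[(F2)] Suppose $\gamma\equiv x$ and $\nu=0$ on a half-strip. A solution which stays sufficiently $C^1$-close there to a point $y\in\pi^{-1}(x)$ converges to it exponentially, with constants locally uniform in $x\in X^\circ$.
\item[(F3)] The linearization at a strip is Fredholm. Its index is the Maslov index of the two paths of Lagrangian subspaces along the boundary. The strip is called \emph{regular} if the linearization is onto. At a constant stationary strip it is invertible.
\item[(F4)] Two regular strips of index $0$, the first ending where the second begins, can be glued. For each sufficiently long neck there is exactly one nearby strip for the concatenated data, and it is regular.
\end{enumerate}

\begin{lem}\label{lem:bubble}
If $Y$ is generic, there are no bubbles.
\end{lem}
\begin{proof}
Let $u$ be a bubble. By Lemma \ref{lem:J}, $\int u^*\sigma$ is a positive real number. Apply the last statement of (F1) in logarithmic coordinates at infinity. It shows that the length of the image of the circle or half-circle of radius $R$ tends to $0$ as $R\to\infty$. If the domain is $\C$, or if the boundary lies in a fiber, Stokes' theorem gives $\int u^*\sigma=0$, since $\vartheta$ vanishes on fibers.

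In the remaining case let $\ell:\R\to Y$ lift the boundary. Then
\[
\int u^*\sigma=\lim_{R\to\infty}\int_{\ell|[-R,R]}\lambda,
\]
and the pair $(\ell(-R),\ell(R))$ approaches $Q$. By Lemma \ref{lem:periods}, the continuous function
\[
R\mapsto\int_{\ell|[-R,R]}\lambda-F(\ell(-R),\ell(R))
\]
eventually takes values in the countable set $P$, so it is eventually constant. As the second term tends to $0$, we get $\int u^*\sigma\in P$. This contradicts genericity.
\end{proof}

Call $x\in X^\circ$ \emph{good} if no path $\ell$ in $Y$ with both end points over $x$ has $\int_\ell\lambda\in\R_{>0}$.

\begin{lem}\label{lem:good}
Assume $Y$ is generic.
\begin{enumerate}
\item[(i)] Good points are dense, and all stationary strips at a good point are constant.
\item[(ii)] For every $x\in X^\circ$ there is $\hbar>0$ such that all stationary strips at $x$ of energy at most $2\hbar$ are constant.
\end{enumerate}
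\end{lem}
\begin{proof}
By Stokes' theorem and Lemma \ref{lem:J}, a stationary strip satisfies
\begin{equation}\label{e:stat}
\mathcal E(u)=\int u^*\sigma=\int_\ell\lambda.
\end{equation}
So it is constant if $x$ is good. On a ball in $X^\circ$, the integrals in the definition of a good point form countably many holomorphic functions $S_j-S_i+\mathrm{const}$. A nonconstant one is real only on a set of measure zero. For a constant one we have $\lambda_i=\lambda_j$, so its value lies in $P$. This proves (i).

If the energy is small, then by (F1) the gradient is uniformly small. So $\pi(\ell(s))$ stays close to $x$, and $\ell$ is a loop in a small ball around one point of $\pi^{-1}(x)$. Now \eqref{e:stat} gives $\mathcal E(u)=0$.
\end{proof}

The same use of (F1), followed by (F2), shows that a solution of the stationary equation with finite energy and bounded image converges at both ends. So it is a stationary strip.

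\section{Main Theorem}
\begin{theo}\label{thm:main}
Let $X$ be a compact connected K\"ahler manifold and $\iota:Y\to T^*X$ an immersed spectral variety of degree $r$. For all but countably many $c\in\C$ with $|c|=1$, there is a local system of $\Lambda$-vector spaces of rank $r$ on $X$ which carries a harmonic norm with spectral variety $c\,\iota:Y\to T^*X$.
\end{theo}

It suffices to treat $c=1$ when $Y$ is generic. We assume this in the next subsection.

\subsection{Proof of Theorem \ref{thm:main}}
\subsubsection{The local system}
\begin{lem}\label{lem:index}
Every strip has index $0$.
\end{lem}
\begin{proof}
Trivialize $u^*TM$ as a complex symplectic bundle for $(I,\sigma)$. The boundary conditions give a path of pairs of \emph{complex} Lagrangian subspaces, transverse at both ends. In the product of two complex Lagrangian Grassmannians the non-transverse pairs form a complex hypersurface, which has real codimension $2$. So the path is homotopic, with fixed ends, to a path of transverse pairs. Its Maslov index is therefore $0$.
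\end{proof}

\begin{lem}\label{lem:compact}
Let $(\gamma,\nu)$ vary in a compact smooth family with fixed good end points, stationary outside a fixed interval. For every $a\in\R$, the space of strips of action at most $a$ is compact.
\end{lem}
\begin{proof}
We first bound the images. Choose $K>\sup|\gamma'|$ and consider $\varphi=\log\rho\circ u-Kt$. It is negative on $t=0$ and near both ends. Where it is positive we have $\rho>1$ and $\nu=0$, so it is subharmonic. At such a point on $t=1$, Lemma \ref{lem:J} gives $\partial_t\varphi\leq|\gamma'|-K<0$. By the maximum principle $\varphi\leq0$, so $\rho\circ u\leq e^K$.

Write $u(s,1)=(\gamma(s),p(s))$. Stokes' theorem gives
\begin{equation}\label{e:energy}
\mathcal E(u)=\int u^*\omega+\frac12\int|\nu|^2
=A(u,\ell)-\int_\R p(\gamma')\,ds+\frac12\int|\nu|^2.
\end{equation}
Thus the energies are bounded above, and the actions are bounded below. By (F1) and Lemma \ref{lem:bubble} the gradients are bounded. So any sequence $u_k$ of our strips has a subsequence converging on compact sets.

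If $s_k\to\pm\infty$, a subsequence of the translates $u_k(s_k+\cdot,\cdot)$ converges to a stationary strip at a good point. This strip is constant by Lemma \ref{lem:good}. Hence the hypothesis of (F2) holds outside an interval independent of $k$, and the convergence is uniform at the ends.
\end{proof}

Every strip enters $\{\rho<1\}$ at interior points near $(0,0)$, where $\nu$ can be varied freely. By unique continuation and the Sard--Smale theorem, all strips for $(\gamma,\nu)$ are regular when $\nu$ is general. The same argument applies in one-parameter families.

For a good point $x$, let $V_x$ be the $\Lambda$-vector space with basis $\{e_y:y\in\pi^{-1}(x)\}$. For a path $\gamma$ between good points $x,x'$ and a general $\nu$, define
\begin{equation}\label{e:transport}
T_\gamma:V_x\to V_{x'},\qquad
T_\gamma e_y=\sum_{y'}\ \sum_{(u,\ell)\text{ from }y\text{ to }y'}q^{A(u,\ell)}\,e_{y'}.
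\end{equation}
By Lemmas \ref{lem:index} and \ref{lem:compact} there are finitely many strips below any given action. So the coefficients lie in $\Lambda$. The path $\gamma$ is allowed to meet the branch locus.

\begin{prop}\label{prop:transport}
The map $T_\gamma$ depends only on the homotopy class of $\gamma$ in $X$. It is the identity for a constant path, and it takes concatenation of paths to composition.
\end{prop}
\begin{proof}
Join two choices of $(\gamma,\nu)$ by a general one-parameter family with fixed end points. As $\lambda$ is closed, the action is locally constant on the space of strips from $y$ to $y'$. The strips of a given action therefore form a compact $1$-manifold, whose boundary consists of the strips for the two choices. So the two counts agree modulo $2$.

For a constant path take $\nu=0$. Only the constant strips occur, and they are regular.

Now concatenate $(\gamma_1,\nu_1)$ and $(\gamma_2,\nu_2)$ along a neck of increasing length. The bounds in Lemma \ref{lem:compact} do not depend on this length. Every limit taken in the middle of the neck is a stationary strip at a good point, hence constant. So strips of bounded action converge to pairs of strips for $(\gamma_1,\nu_1)$ and $(\gamma_2,\nu_2)$. By (F4), for a long neck they correspond bijectively to such pairs. Actions add under this correspondence, which gives $T_{\gamma_2}T_{\gamma_1}$.
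\end{proof}

Thus there is a local system $V$ of rank $r$ on $X$, with stalks $V_x$ at good points and with parallel transport \eqref{e:transport}.

\subsubsection{The harmonic norm}
At a good point $x$ put
\[
\Big\|\sum_yc_ye_y\Big\|_x=\max_y|c_y|.
\]
Fix any $x_0\in X^\circ$, and let $\hbar$ be given by Lemma \ref{lem:good}(ii) for $x_0$. On a small coordinate ball $U$ around $x_0$, number the sheets of $Y$ and choose primitives $S_i$ of $\lambda_i$. For $x,x'\in U$ let $\gamma_{x,x'}$ be the segment from $x$ to $x'$, parametrized by a fixed cutoff function.

\begin{lem}\label{lem:short}
If $U$ is small enough, there are exactly $r$ strips for $(\gamma_{x,x'},0)$ of action less than $\hbar$. They are regular, and for the $i$-th one the path $\ell$ stays in the $i$-th sheet near $x_0$, so that its action is $\re(S_i(x')-S_i(x))$.
\end{lem}
\begin{proof}
By (F3) and the implicit function theorem, each of the $r$ constant strips at $x_0$ deforms to a unique nearby regular strip when $x,x'$ are close to $x_0$. These strips have the stated actions.

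Let $x_k,x_k'\to x_0$, and let $u_k$ be strips for $(\gamma_{x_k,x_k'},0)$ of action less than $\hbar$. As in Lemma \ref{lem:compact}, their images and gradients are bounded, and \eqref{e:energy} gives $\limsup\mathcal E(u_k)\leq\hbar$. Any limit of translates of the $u_k$ is a stationary strip at $x_0$ of energy at most $\hbar$, hence constant. As $\pi^{-1}(x_0)$ is finite and the domain is connected, $u_k$ and its boundary lift are uniformly close, with their derivatives, to a single constant strip for large $k$. By (F2), $u_k$ is then one of the $r$ strips found above.
\end{proof}

Shrink $U$ so that $|S_i(x')-S_i(x)|<\hbar$ for all $x,x'\in U$, and let $x,x'\in U$ be good. The cobordism in Proposition \ref{prop:transport} treats each value of the action separately. So we may use $\nu=0$ to compute the terms of action less than $\hbar$. Lemma \ref{lem:short} gives
\[
T_{\gamma_{x,x'}}=D+D',\qquad D=\operatorname{diag}\big(q^{\re(S_i(x')-S_i(x))}\big),
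\]
where all entries of $D'$ have absolute value at most $e^{-\hbar}$. For $0\neq e=\sum c_ie_i\in V_x$ we have
\[
\|D'e\|_{x'}\leq e^{-\hbar}\|e\|_x<\|De\|_{x'}.
\]
The ultrametric inequality therefore gives the exact formula
\begin{equation}\label{e:exact}
\|T_{\gamma_{x,x'}}e\|_{x'}=\|De\|_{x'}=\max_i|c_i|\,e^{-\re(S_i(x')-S_i(x))}.
\end{equation}
Fix $x$ and extend the basis of $V_x$ to a flat frame on $U$. The right side of \eqref{e:exact} defines a continuous family of norms on $U$ of the form \eqref{e:norm}, which agrees with the given norms at all good points. Good points are dense, so these families agree on overlaps. They form a harmonic norm with spectral variety $Y$, and Theorem \ref{thm:main} is proved.\qed

\subsection{Higgs bundles with arbitrary Chern classes}
\begin{theo}\label{thm:appl}
Let $(E,\theta)$ be any Higgs bundle on a smooth complex projective variety $X$. Let $Z$ be a mild component of its spectral variety, with normalization $Y$.
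\begin{enumerate}
\item[(a)] If every linear representation of $\pi_1(X)$ in characteristic $2$ has finite image, then $Z$ is the zero section.
\item[(b)] If $\pi_1(X)$ contains no free group of rank $2$, then $Y\to X$ is \'etale.
\item[(c)] Let $f:X\to C$ be a fibration onto a curve such that the fundamental group of a general fiber has finite image in $\pi_1(X)$. Then $Y$ is the normalization of $X\times_C\Sigma$ for a smooth curve $\Sigma$ finite over $C$, and the tautological $1$-form on $Y$ is pulled back from $\Sigma$.
\end{enumerate}
\end{theo}

\subsubsection{The immersed case}
\begin{proof}
Assume $Y$ is smooth and immersed. This is automatic if $n\leq2$, and here $X$ need only be compact K\"ahler. The conclusions are unchanged by rotation, so we may take $V$ as in Theorem \ref{thm:main} with $c=1$.

Part (a) is Proposition \ref{prop:max}(i) for the identity map of $X$. In (b), the monodromy group of $V$ is a finitely generated linear group with no free subgroup of rank $2$. It is virtually solvable by the Tits alternative \cite{tits}, and Proposition \ref{prop:max}(ii) applies.

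In (c), Proposition \ref{prop:max}(i) shows that the $\lambda_i$ vanish on general fibers of $f$. Let $Y\to\Sigma\to C$ be the Stein factorization. The closed form $\lambda$ vanishes on general fibers of $Y\to\Sigma$, so it is the pull-back of a holomorphic form on $\Sigma$. As $f$ has connected fibers, $X\times_C\Sigma$ is irreducible, and $Y\to X\times_C\Sigma$ is finite and surjective. Over a dense open set, $Y\to Z$ factors through this map. Since $Y\to Z$ has degree $1$, so does $Y\to X\times_C\Sigma$.
\end{proof}

\subsubsection{The general case}
\begin{proof}
Let $n\geq3$. The proof of Lemma \ref{lem:closed}, applied on a resolution, shows that $\lambda$ is closed. Let $S\subset X$ be a general complete intersection surface of large multidegree. Then $\pi_1(S)\cong\pi_1(X)$ by the Lefschetz theorem, and $S$ avoids the image of the locus where $Y$ is singular or not immersed. By Bertini's theorem $\pi$ is transverse to $S$, and $Y_S=\pi^{-1}(S)$ is smooth and connected.

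We claim that the induced map $Y_S\to T^*S$ is an immersion. Put $H=T^*X|_S$. Transversality says that $TY+TH=TM$ along $Y_S$. As $TY$ is Lagrangian, taking $\sigma$-orthogonals gives $TY\cap(TH)^\perp=0$. But $(TH)^\perp$ is the kernel of the differential of $H\to T^*S$, which proves the claim. So the immersed case applies to $Y_S$.

In (a), the forms $\lambda_i$ vanish on $S$. Varying $S$, they vanish on general tangent planes of $X$, so $\lambda=0$.

In (b), $Y_S\to S$ is \'etale. A general $S$ meets every divisor of $X$ transversally at a general point of that divisor, so $\pi$ has no branch divisor. By purity of the branch locus, $\pi$ is \'etale.

In (c), let $X_t$ be a general fiber. The fundamental group of each component of $X_t\cap S$ has finite image in $\pi_1(S)=\pi_1(X)$. By Theorem \ref{thm:main} and Proposition \ref{prop:max}(i), the $\lambda_i$ vanish on $X_t\cap S$. Varying $S$, they vanish on $X_t$. We conclude with the Stein factorization as before.
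\end{proof}

\subsection{Singularities in codimension two}\label{subs:example}
The following construction, modelled on that of Bogomolov and de Oliveira \cite{bdo}, shows that codimension $3$ is optimal.

Let $A$ be an abelian threefold and $dz$ a nonzero holomorphic $1$-form on it. Take a high even power of a symmetric ample line bundle. Its odd sections vanish at the $64$ points of $A[2]$ and realize arbitrary odd $3$-jets there. Choose a general odd section whose differential at each of these points is a multiple of $dz$. Its zero locus $S$ is a smooth surface stable under $-1$. Let $Y$ be the blow-up of $S$ along $A[2]$, and let $X=Y/\pm1$, the minimal resolution of $S/\pm1$.

By the Lefschetz theorem, the preimage of $S$ in $\C^3$ is simply connected. The group $\mathbb Z^6\rtimes\{\pm1\}$ acts on it and is generated by involutions with fixed points there. Hence $S/\pm1$ and $X$ are simply connected.

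Near a point of $A[2]$, the local primitive $z$ vanishing at that point restricts to an odd function on $S$, with zero linear term and nonzero cubic term. So there are coordinates $(w,y)$ on $Y$ and $(x,y)=(w^2,y)$ on $X$ in which $z=w^3h(x,y)$ with $h(0,y)\not\equiv0$. Then
\[
dz=w\Big(\frac32h+x\,\partial_xh\Big)dx+w^3\,\partial_yh\,dy.
\]
Thus $dz$ is a section of $\pi^*\Omega^1_X$ and defines a Higgs field on $\pi_*\mathcal O_Y$. Its spectral variety is not the zero section. The normalization of that variety is $Y$, which is immersed outside the finitely many points where $w=h=0$.

\subsection{Complex local systems}
We end by determining which smooth spectral varieties lie in the image of the Hitchin map on the moduli space of Higgs bundles with vanishing Chern classes.

\begin{prop}\label{prop:complex}
Let $X$ be projective and $Y\subset T^*X$ a compact connected complex submanifold of dimension $n$ and degree $r$. The Higgs bundles of rank $r$ with spectral variety $Y$ are the direct images $\pi_*L$ of line bundles on $Y$. They are stable, and
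\[
\ch(\pi_*L)=\pi_*\exp\Big(c_1(L)-\frac12c_1(K_{Y/X})\Big)\quad\text{in }H^*(X,\mathbb Q).
\]
Such a Higgs bundle corresponds to a complex local system if and only if $L^{\otimes2}$ is numerically equivalent to $K_{Y/X}$.
\end{prop}
\begin{proof}
The sheaf on $M$ defined by such a Higgs bundle is Cohen--Macaulay, with length $1$ at the generic point of $Y$. So it is a maximal Cohen--Macaulay module of rank $1$ on the smooth variety $Y$, that is, a line bundle. Conversely $\pi_*L$ is locally free. It has no invariant subsheaf of rank strictly between $0$ and $r$, so it is stable.

As $Y$ is Lagrangian, its normal bundle is $\Omega^1_Y$. Hence
\[
T_Y+\Omega^1_Y=\pi^*(T_X+\Omega^1_X)
\]
in $K$-theory. It follows that $\hat A(Y)^2=\pi^*\hat A(X)^2$, and so $\hat A(Y)=\pi^*\hat A(X)$. Since the Todd class is $e^{c_1/2}\hat A$, the formula follows from Grothendieck--Riemann--Roch.

Put $\delta=c_1(L)-\frac12c_1(K_{Y/X})$. If $\delta=0$, all rational Chern classes of $\pi_*L$ vanish, and $\pi_*L$ corresponds to a local system by \cite{simpson}. Conversely, suppose these classes vanish, and let $H$ be the pull-back to $Y$ of an ample class. Then $\delta\cdot H^{n-1}=0$ and, if $n\geq2$, also $\delta^2\cdot H^{n-2}=0$. As $H$ is ample, the Hodge index theorem gives $\delta=0$.
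\end{proof}

\begin{thebibliography}{99}
\bibitem{abouzaid} M. Abouzaid, \emph{The family Floer functor is faithful}, J. Eur. Math. Soc. \textbf{19} (2017).
\bibitem{bdo} F. Bogomolov and B. de Oliveira, \emph{Symmetric differentials of rank 1 and holomorphic maps}, Pure Appl. Math. Q. \textbf{7} (2011).
\bibitem{bkt} Y. Brunebarbe, B. Klingler and B. Totaro, \emph{Symmetric differentials and the fundamental group}, Duke Math. J. \textbf{162} (2013).
\bibitem{cn} T.-H. Chen and B. C. Ng\^o, \emph{On the Hitchin morphism for higher-dimensional varieties}, Duke Math. J. \textbf{169} (2020); see also arXiv:1711.02592.
\bibitem{floer} A. Floer, \emph{Morse theory for Lagrangian intersections}, J. Differential Geom. \textbf{28} (1988).
\bibitem{gmn} D. Gaiotto, G. Moore and A. Neitzke, \emph{Spectral networks}, Ann. Henri Poincar\'e \textbf{14} (2013).
\bibitem{gs} M. Gromov and R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES \textbf{76} (1992).
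\bibitem{hl} S. He and J. Liu, \emph{On the spectral variety for rank two Higgs bundles}, Proc. Lond. Math. Soc. \textbf{129} (2024).
\bibitem{hlm} S. He, J. Liu and N. Mok, \emph{The spectral base and quotients of bounded symmetric domains}, preprint, 2024.
\bibitem{ik} Y. Ike and T. Kuwagaki, \emph{Microlocal categories over Novikov rings}, preprint, 2023.
\bibitem{knps} L. Katzarkov, A. Noll, P. Pandit and C. Simpson, \emph{Harmonic maps to buildings and singular perturbation theory}, Comm. Math. Phys. \textbf{336} (2015).
\bibitem{ks} M. Kontsevich and Y. Soibelman, \emph{Holomorphic Floer theory I: exponential integrals in finite and infinite dimensions}, preprint, 2024.
\bibitem{ms} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.
\bibitem{nho} Y. J. Nho, \emph{Family Floer theory, non-abelianization, and spectral networks}, preprint, 2023.
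\bibitem{oh} Y.-G. Oh, \emph{Floer cohomology of Lagrangian intersections and pseudo-holomorphic disks I}, Comm. Pure Appl. Math. \textbf{46} (1993).
\bibitem{pw} A. Patel and D. Weissmann, \emph{The Hitchin morphism for K-trivial varieties}, arXiv:2604.03217.
\bibitem{rs} J. Robbin and D. Salamon, \emph{Asymptotic behaviour of holomorphic strips}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{18} (2001).
\bibitem{seidel} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Math. Soc., 2008.
\bibitem{simpson} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES \textbf{75} (1992).
\bibitem{sv} J. Solomon and M. Verbitsky, \emph{Locality in the Fukaya category of a hyperk\"ahler manifold}, Compos. Math. \textbf{155} (2019).
\bibitem{tits} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra \textbf{20} (1972).
\bibitem{varma} R. Varma, \emph{On Higgs bundles on elliptic surfaces}, arXiv:1403.3924.
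\end{thebibliography}
\end{document}
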